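\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ds}{\mathbf s}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hL}{\widehat\Lambda}

\title{Knots in fibered 3-manifolds are determined by their complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the oriented knot complement conjecture for every closed oriented 3-manifold whose fundamental group is residually poly-$\Z$. This includes all surface bundles over the circle, all Seifert fibered spaces with positive first Betti number, and their connected sums. As an application, every closed oriented 3-manifold has a finite cover in which knots are determined by their complements. The main step needs no hypothesis on the manifold: the core of a purely cosmetic surgery dies in every poly-$\Z$ quotient of the fundamental group.
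\end{abstract}

\maketitle

\section{Introduction}

The \emph{oriented knot complement conjecture} \cite[Problem 1.81(D)]{Kirby}, \cite[Conjecture 6.2]{Gordon} predicts that a knot in a closed oriented 3-manifold $N$ is determined by its oriented exterior, provided that this exterior is irreducible and is not a solid torus. Gordon and Luecke \cite{GL} proved it for $S^3$, and Gabai \cite{Gabai} for $S^2\times S^1$ and torus bundles. Cremaschi and Yarmola \cite{CY} treated orientable circle bundles over orientable surfaces of genus at least two. We prove it under a condition on $\pi_1N$ which holds in all these cases, and also for many hyperbolic manifolds.

A group is \emph{poly-$\Z$} if it has a finite subnormal series with infinite cyclic factors. It is \emph{residually poly-$\Z$} if each non-trivial element survives in a poly-$\Z$ quotient. We write $\cong^+$ for orientation-preserving homeomorphism.

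\begin{theorem}\label{main}
Let $M$ be a compact connected oriented 3-manifold bounded by a torus, and let $s_1,s_2$ be slopes with $M(s_1)\cong^+M(s_2)$. If $\pi_1M(s_1)$ is residually poly-$\Z$, then either $s_1=s_2$ or the cores of both fillings are unknots.
\end{theorem}

An orientation-preserving homeomorphism between knot exteriors in $N$ therefore extends over $N$, unless both knots are unknots. This gives:

\begin{corollary}\label{compl}
Let $N$ be a closed oriented 3-manifold with residually poly-$\Z$ fundamental group. Two knots in $N$ have orientation-preservingly homeomorphic exteriors if and only if an orientation-preserving homeomorphism of $N$ takes one to the other.
\end{corollary}

Theorem \ref{main} comes from two results that hold for every $M$. Recall that the \emph{rational longitude} $\lambda$ is the slope of finite order in $H_1(M)$. We complete it to a basis $\mu,\lambda$ of $H_1(\partial M)$, and write $\ds(q,p)$ for the Dedekind sum.

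\begin{theorem}\label{slopes}
Suppose that $s_1\neq s_2$ and $M(s_1)\cong^+M(s_2)$. Then $\lambda$ is null-homologous in $M$, and $s_i=p\mu+q_i\lambda$ with $p>0$ and $\ds(q_1,p)=\ds(q_2,p)$.
\end{theorem}

\begin{theorem}\label{cores}
Suppose that $s_1\neq s_2$ and $M(s_1)\cong^+M(s_2)$. Then, for $i=1,2$, every homomorphism from $\pi_1M(s_i)$ to a poly-$\Z$ group kills the core of the filling.
\end{theorem}

Other known results on the conjecture concern:
\begin{itemize}
\item null-homologous knots in $L$-spaces \cite{Gainullin};
\item manifolds with finite fundamental group, and knots with non-zero isotropic homology class in rational homology spheres \cite{Lee};
\item null-homologous knots in certain manifolds with $b_1\leq2$ \cite{IJT};
\item null-homotopic knots in arbitrary closed 3-manifolds (see \cite[\S1.2]{Lee} for this recent result, which we do not use).
\end{itemize}
For knots in $S^3$, a proof of the stronger purely cosmetic surgery conjecture is given in the preprint \cite{OAI}.

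The closest predecessor of Theorem \ref{slopes} is Lee's theorem on isotropic knots \cite{Lee}, which is its first assertion when $b_1(M)=1$ and $p=1$. For knots in homology spheres, the equality of Dedekind sums is due to Boyer and Lines \cite{BL}. The idea of regarding a cosmetic surgery as a definite cobordism from a manifold to itself appears in Lidman's note \cite{Lidman}; see also \cite{DLM}. Donaldson's theorem was applied to cyclic covers in \cite{FHMT}, and the related question of diagonalizing forms over $\Z[t^{\pm1}]$ is studied in \cite{Kawauchi}. Our use of skew fields follows Cochran, Orr and Teichner \cite{COT}. What is new here is to diagonalize in a whole tower of finite covers and to pass to the profinite limit.

\medskip
\textbf{Applications to surface bundles and finite covers.} The hypothesis of Theorem \ref{main} can be verified for large families.

\begin{theorem}\label{examples}
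A closed oriented 3-manifold has residually poly-$\Z$ fundamental group, and so satisfies Corollary \ref{compl}, if it is
\begin{enumerate}
\item[(a)] a surface bundle over the circle;
\item[(b)] a Seifert fibered space with $b_1>0$;
\item[(c)] a union of Seifert pieces with orientable bases of positive genus, in which each gluing torus joins two different pieces whose fibers do not match; or
\item[(d)] a connected sum of manifolds with residually poly-$\Z$ fundamental groups.
\end{enumerate}
\end{theorem}

The main theorem of \cite{CY} is contained in case (b). Case (a) places no restriction on the monodromy.

\begin{corollary}\label{virtual}
Every closed oriented 3-manifold has a finite cover $N$ such that knots in $N$, and in all finite covers of $N$, are determined by their oriented complements.
\end{corollary}

\begin{remark}
We do not settle the conjecture in general. A non-trivial residually poly-$\Z$ group has infinite abelianization, so Theorem \ref{main} says nothing new about rational homology spheres. It also misses manifolds whose commutator subgroup is non-trivial and perfect. In such manifolds, Theorems \ref{slopes} and \ref{cores} restrict a counterexample but do not exclude one.
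\end{remark}

\textbf{Organization.} Section \ref{bkg} states the results that we quote. Section \ref{proofs} proves Theorems \ref{slopes}, \ref{cores} and \ref{main}, in that order. Section \ref{apps} proves Theorem \ref{examples} and Corollary \ref{virtual}.

\section{Background}\label{bkg}

\subsection*{Lattices}
Let $V$ be a smooth compact connected oriented 4-manifold with negative semidefinite intersection form. Let $L$ be $H_2(V;\Z)$ modulo the radical, with the sign of the form reversed. By duality, $L^*/L$ is a subquotient of $\Tors H_1(\partial V)$. A covector $\xi\in L^*$ is \emph{characteristic} if $\ip{\xi}{x}\equiv\ip xx \pmod 2$ for all $x\in L$. Each such $\xi$ comes from a spin$^c$ structure that is torsion on $\partial V$. We use two results.

\begin{itemize}
\item (Behrens--Golla \cite[Theorem 1.1]{BG}.) There is a constant $c$, depending only on $\partial V$, such that $|\xi|^2\geq \operatorname{rank}L-c$ for all characteristic $\xi$. This is stated for connected boundary; drilling out an arc reduces the case of two components to it.
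\item (Elkies \cite{Elkies}.) A positive definite unimodular lattice has an orthonormal basis if all its characteristic vectors satisfy $|\xi|^2\geq\operatorname{rank}$.
\end{itemize}

\subsection*{Poly-$\Z$ groups}
Put $\mathcal P_0=\{1\}$. Let $\mathcal P_{n+1}$ consist of the groups having a finitely generated free abelian normal subgroup with quotient in $\mathcal P_n$. These classes are closed under subgroups and finite products. Their union is the class of poly-$\Z$ groups, as one sees by taking successive kernels of maximal free abelian quotients.

A poly-$\Z$ group embeds in some $GL_r(\Z)$, and all its subgroups are separable \cite{Segal}. Its profinite completion thus has a subnormal series with factors $\widehat\Z$, and is left-orderable as an abstract group. Direct products and subgroups of left-orderable groups are left-orderable, and the rational group ring of such a group has no zero divisors. If the group is also solvable, this ring is an Ore domain; compare \cite[\S2]{COT}.

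Let $B$ be poly-$\Z$ and let $0\neq w\in\Z B$. By Linnell's theorem \cite{Linnell}, $w$ acts injectively on $\ell^2(B)$. If $Q_i$ is a tower of finite quotients of $B$ whose kernels intersect trivially, L\"uck's approximation theorem \cite{Luck} then gives
\begin{equation}\label{luck}
\dim\ker\bigl(w\colon\Q[Q_i]\to\Q[Q_i]\bigr)\big/|Q_i|\longrightarrow0 .
\end{equation}

\subsection*{Gabai's theorem}
An \emph{I-cobordism} between closed surfaces $T,T'$ is a compact 3-manifold with boundary $T\sqcup T'$ into which both $H_1(T)$ and $H_1(T')$ inject. Their rational images then coincide. Let $M$ be irreducible with torus boundary $T$, and let $S$ be a closed incompressible norm-minimizing surface with $[S]\neq0$ in $H_2(M)$. Assume that every surface I-cobordant to $T$ within $M\smallsetminus S$ is boundary parallel. Then, for all slopes $s$ but at most one, the core of $M(s)$ has infinite order in $\pi_1M(s)$. This is \cite[Theorem 1.8]{Gabai}; see also \cite[\S2]{Ni}.

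\section{Cosmetic surgeries and poly-$\Z$ quotients}\label{proofs}

Throughout this section, $T=\partial M$, the slopes $s_1,s_2$ are distinct, and $N_i=M(s_i)$ has core $K_i$. We fix an orientation-preserving diffeomorphism $f\colon N_2\to N_1$.

Let $d$ be the order of $\lambda$ in $H_1(M)$. For $s\neq\lambda$ we have $b_1(M(s))=b_1(M(\lambda))-1$ and
\[
|\Tors H_1(M(s))|=d\,|s\cdot\lambda|\,|\Tors H_1(M)|.
\]
Hence neither $s_i$ is $\lambda$, and we can write $s_i=p\mu+q_i\lambda$ with a common $p>0$. Set $m=|q_2-q_1|$ and $\Delta=pm$.

\medskip
\textbf{Proof Outline.} The surgery gives a cobordism from $N_1$ to itself. We stack infinitely many copies of it, or of a finite cover, and show that the resulting lattice is diagonal (Proposition \ref{diag}). Together with a signature computation, this yields Theorem \ref{slopes}.

Theorem \ref{cores} is proved by induction on the classes $\mathcal P_n$. If the cores die in all quotients from $\mathcal P_n$, then the cobordism lifts to a tower of covers. In the limit, the diagonal bases give a module of rank one over a group ring without zero divisors. This forces the basis vector to lie in a single copy of the cobordism, where it gives a homological relation that kills the cores in $\mathcal P_{n+1}$. Gabai's theorem then gives Theorem \ref{main}.

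\subsection{The cobordism and its covers}

Let $W$ be the union of $N_1\times[0,1]$ and $N_2\times[1,2]$ along $M\times\{1\}$. Its boundary consists of the two \emph{ends} $-N_1$ and $N_2$, and a lens space of order $\Delta$ formed by the two filling solid tori. Note that $W\simeq N_1\cup_MN_2$.

A finite quotient $G$ of $\pi_1M$ is \emph{admissible} if $s_1$ and $s_2$ die in $G$, and $f_*$ matches the kernels of the induced maps $\pi_1N_i\to G$. We denote the associated covers by $M_G$, $N_{i,G}$ and $W_G$. Let $C_G$ be the image of $\pi_1T$ in $G$. Then $M_G$ has $r_G=|G|/|C_G|$ boundary tori. On the $i$-th one, the slopes lift to slopes $s_{1,i},s_{2,i}$ at distance $\Delta_G=\Delta/|C_G|$.

The group $H_2(W_G,M_G)$ is free on the meridian disks. A class $x\in H_2(W_G)$ therefore has \emph{coordinates} $(a,b)\in\Z^{r_G}\times\Z^{r_G}$, and the pairs that occur are those satisfying
\begin{equation}\label{rel}
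\textstyle\sum_ia_is_{1,i}=\sum_ib_is_{2,i}\quad\text{in }H_1(M_G).
\end{equation}
Over $\Q$ these pairs form a space $U_G$, which has dimension $r_G$ by duality. Wall's computation \cite{Wall} shows that $x\cdot x'=\pm\Delta_G\sum_i b_ia_i'$. The sign depends only on the oriented torus $T$ and the ordered pair $(s_1,s_2)$. Exchanging $N_1$ and $N_2$ reverses it, so we may assume that
\begin{equation}\label{form}
\textstyle\ip x{x'}:=-x\cdot x'=\Delta_G\sum_ib_ia_i'.
\end{equation}
We then orient $\lambda$ so that $s_2=s_1+m\lambda$.

We call $G$ \emph{definite} if \eqref{form} is positive definite on $U_G$, or equivalently if $\sigma(W_G)=-r_G$. The trivial quotient is definite, since its space is spanned by $(1,1)$.

Each lens space in $\partial W_G$ can be filled with a negative definite linear plumbing $P_G$ of determinant $\Delta_G$. This is the minimal resolution of a cyclic quotient singularity, or a ball if $\Delta_G=1$. The action of $G$ extends over the plumbings, since $C_G$ acts on the lens space through the standard torus action. We refer to the core spheres of the plumbings simply as \emph{spheres}.

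Suppose that $\ker(\pi_1T\to G)=\langle s_1,e\lambda\rangle$ for some $e\mid m$. Then $P_G$ is the chain $A_{m/e-1}$ of $(-2)$-spheres. To see the sign, replace $M_G$ by a solid torus with meridian $e\lambda$. The handles passing through the slopes $s_1+je\lambda$, $0\leq j\leq m/e$, then form a definite cobordism. It is the union of the corresponding $W$ with a chain of $(\pm2)$-spheres, and it is negative by \eqref{form}.

Let $X$ be obtained from $W$ by gluing its ends with $f$. For admissible $G$, the group $\pi_1X$ maps onto $G\rtimes\Z$, compatibly with passing to admissible quotients of $G$. The associated cover $Z_G$ is a stack of copies of $W_G$ indexed by a \emph{time} $j\in\Z$. The generator $t$ of $\Z$ shifts time by one. Filling in all the plumbings gives a manifold $\overline Z_G$.

\begin{lemma}\label{mult}
Let $G'\to G$ be admissible quotients with $|C_{G'}|=|C_G|$. If $G$ is definite, then so is $G'$.
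\end{lemma}

\begin{proof}
Here $\overline Z_{G'}/\langle t\rangle\to\overline Z_G/\langle t\rangle$ is an unbranched cover of closed manifolds. Its degree is $r_{G'}/r_G$, and $P_{G'}=P_G$. Multiplicativity and additivity of the signature give $\sigma(W_{G'})/r_{G'}=\sigma(W_G)/r_G$.
\end{proof}

Now let $G$ be definite. Each of the coordinates $a$ and $b$ then identifies $U_G$ with $\Q^{r_G}$. So both ends include into $W_G$ by isomorphisms on $H_1(\,\cdot\,;\Q)$, and classes carried by the ends have zero coordinates. Let $L_G$ be $H_2(\overline Z_G;\Z)$ modulo its radical. By Mayer--Vietoris, it is a positive definite lattice spanning
\[
\textstyle E_G=\bigoplus_{j\in\Z}E_{G,j},
\]
where $E_{G,j}$ is the orthogonal sum of a copy $U_{G,j}$ of $U_G$ and the span of the spheres at time $j$. An element of $L_G$ orthogonal to all the spheres is represented in $H_2(Z_G;\Z)$.

\begin{lemma}\label{integral}
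Let $G$ be definite.
\begin{enumerate}
\item[(i)] An element of $L_G\cap U_{G,0}$ has integer coordinates that satisfy \eqref{rel} over $\Z$.
\item[(ii)] For every $j$ and $i$, there is a class in $H_2(Z_G;\Z)$ supported at times $\geq j$ whose $a$-coordinate at time $j$ is the $i$-th basis vector. The same holds for times $\leq j$ and the $b$-coordinate.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to homotopy, adding a copy of $W_G$ on top of a stack attaches the solid tori with meridians $s_{2,i}$. The relative $H_2$ is $\Z^{r_G}$, and it records the $b$-coordinate at the top time. A class for which this coordinate vanishes therefore comes from the shorter stack. The same holds at the bottom with the $a$-coordinate. Repeating this proves (i).

For (ii), let $Z_{\geq j}$ be the part of $Z_G$ at times $\geq j$. It is built from its boundary cut by attaching cells of dimensions 2 and 3, so $H_1(Z_{\geq j})$ is finitely generated. The map $H_1(Z_{\geq j+1})\to H_1(Z_{\geq j})$ is onto, and the two groups are isomorphic via $t$. Hence the map is injective, and $H_2(Z_{\geq j})\to H_2(Z_{\geq j},Z_{\geq j+1})=\Z^{r_G}$ is onto. The other statement is symmetric.
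\end{proof}

\subsection{Diagonalization}

\begin{proposition}\label{diag}
If $G$ is definite, then $L_G$ has an orthonormal basis.
\end{proposition}

\begin{proof}
We drop $G$ from the notation and put $R=\Z[t^{\pm1}]$. The $R$-module $L$ is finitely generated. For a finite interval $I$, let $L_I\subset E_I$ be the lattice of the part of $\overline Z$ with times in $I$. The boundary of this part does not depend on $I$. So there is a constant $c$ such that $|L_I^*/L_I|\leq c$, and such that $|\xi|^2\geq\dim E_I-c$ for all characteristic $\xi\in L_I^*$. Taking long intervals, we obtain:
\begin{itemize}
\item[$(*)$] If $\xi\in\prod_jE_j$ is periodic and characteristic for $L$, then the mean of $|\xi_j|^2$ is at least $\dim E_0$.
\end{itemize}

Let $L^\#=\{x\in E:\ip xL\subset\Z\}$. Since $L^\#\cap E_I\subset L_I^*$, we have $|L^\#/L|\leq c$. Thus some power of $t$ acts trivially on $L^\#/L$. For $x,y\in L^\#$ it follows that $\ip xy\equiv\ip x{t^ny}=0\pmod\Z$ for a suitable large $n$. Hence $L^\#$ is integral, and so it equals its own dual in $E$. As the $R$-dual of $L$, it is projective, because $R$ has global dimension two. Consequently
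\[
L^\#_n=L^\#/(t^n-1)L^\#,\qquad \textstyle\ip{\bar x}{\bar y}=\sum_{k}\ip x{t^{kn}y},
\]
is a unimodular lattice of rank $n\dim E_0$.

We have $\ip{\bar x}{\bar x}\equiv\ip xx\pmod 2$, so a characteristic vector of $L_n^\#$ lifts to a periodic characteristic covector for $L$. By $(*)$ and Elkies' theorem, $L_n^\#$ has an orthonormal basis.

We next lift this basis. Let $\bar e\in L_n^\#$ be a unit vector. Its component at time $j\in\Z/n$ lies in $L_{\{j\}}^*$, and so has norm at least $1/c$ if it is non-zero. Thus $\bar e$ has at most $c$ non-zero components. The lattice $L$ is generated by vectors whose time supports have diameter at most some $c_0$. For $n$ large, the support of $\bar e$ has a gap longer than $c_0$. Cutting there gives a unit vector $e\in E$. For each generator $x$, the number $\ip ex$ is either $0$ or $\ip{\bar e}{\bar x}$, so $e\in L^\#$.

The unit vectors of $L^\#$ span an orthogonal summand. We have shown that its $t$-invariant complement vanishes modulo $t^n-1$. Being torsion-free over $R$, the complement is zero.

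Finally, suppose that $L\neq L^\#$. Choose a non-zero homomorphism $\theta\colon L^\#/L\to\Q/\Z$. For each basis vector $e$, choose $\xi_e\in[-1,1]$ with $\xi_e\equiv1+2\theta(e)\pmod 2$, periodically in time. Then $\sum_e\xi_ee$ is characteristic for $L$, and some $|\xi_e|$ is less than $1$. This contradicts $(*)$.
\end{proof}

\begin{lemma}\label{free}
In the setting of Lemma \ref{mult}, with $G$ definite, the group $F=\ker(G'\to G)$ acts freely on the unit vectors of $L_{G'}$ taken up to sign. Push-forward identifies the $F$-orbits of unit vectors with the unit vectors of $L_G$.
\end{lemma}

\begin{proof}
The group $F$ acts freely on $\overline Z_{G'}$. Suppose that $ze=\pm e$ for a unit vector $e$ and some $z\in F$ of prime order.

If $z$ has order two, represent $e$ by a surface $\Sigma$ transverse to $z\Sigma$. Then $z$ acts freely on $\Sigma\cap z\Sigma$, so $\ip e{ze}$ is even, which is false.

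If $z$ has odd order, choose $n$ so that $t^n$ commutes with $z$. The space $E_{G'}/(t^n-1)$ is a free $\Q[\langle z\rangle]$-module, so $z$ has trace zero on it. But $z$ permutes an orthonormal basis up to sign, it fixes $\bar e$, and it cannot negate a vector. So its trace is positive, a contradiction.

The last assertion follows from the formula $\ip{\pi_*x}{\pi_*y}=\sum_{g\in F}\ip x{gy}$ for the push-forward $\pi_*$, which is onto over $\Q$.
\end{proof}

\subsection{The slopes}

\begin{proof}[Proof of Theorem \ref{slopes}]
We proceed in three steps.

\smallskip
\textbf{Step 1.} \emph{The order $d$ divides $m$.}

Apply Proposition \ref{diag} to the trivial quotient. The lattice is $R^\kappa$ with the standard Hermitian form, where $\kappa-1$ is the number of spheres at each time. The spheres at time $0$ are the rows of a $(\kappa-1)\times\kappa$ matrix over $R$. Their Gram matrix is constant, with determinant $\Delta$. The conjugates of the signed maximal minors form a vector $v\in R^\kappa$ orthogonal to all the spheres. By the Cauchy--Binet formula, its Hermitian norm is the constant $\Delta$.

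Write $v=u(t)x$ with $u\in\Q[t^{\pm1}]$, where $x$ spans $U$ at time $0$. Then $u(t)u(t^{-1})$ is constant, so $u$ is a monomial. After a shift, $v$ lies at time $0$, and by \eqref{form} its coordinates are $\pm(1,1)$. Lemma \ref{integral}(i) now gives $s_1=s_2$ in $H_1(M)$. This says that $d\mid m$.

In particular, $H_1(N_1)$ and $H_1(N_2)$ are the same quotient $H$ of $H_1(M)$. Every finite quotient of $H$ by a characteristic subgroup is admissible. Put $\tau=|\Tors H|$, and consider
\[
A=H/\tau H\qquad\text{and}\qquad A_0=dH/\tau dH,
\]
where $H$ maps to $A_0$ by multiplication by $d$. The kernels on $\pi_1T$ are $\langle s_1,d\lambda\rangle$ and $\langle s_1,\lambda\rangle$, respectively. So $|C_A|=pd$ and $|C_{A_0}|=p$.

\smallskip
\textbf{Step 2.} \emph{The Dedekind sums agree, and $A_0$ is definite.}

Put $\delta=12p\,(\ds(q_1,p)-\ds(q_2,p))$. By \cite{APS}, the difference $\sigma(W_{A_0})-|A_0|\,\sigma(W)$ is a sum of signature defects of the boundary covers. The defects of the two ends cancel, thanks to $f$. The lens space contributes $r_{A_0}$ times the defect of its $p$-fold cover.

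To find this defect, replace $M$ by a solid torus with meridian $\lambda$, and take the $p$-fold cyclic cover. Both signatures are then $-1$. The ends are the lens spaces $L(p,q_i)$, whose defects are $4p\,\ds(q_i,p)$ up to a common sign. So the defect we want is $p-1\pm\delta/3$. Since $|A_0|=p\,r_{A_0}$, we get
\[
\sigma(W_{A_0})/r_{A_0}=-1\pm\delta/3 .
\]
The left side lies in $[-1,1)$, because the transfer of $(1,1)$ has negative square. Hence $|\delta|<6$, and it suffices to show that $6\mid\delta$.

The number $12p\,\ds(q,p)$ is an even integer. It is divisible by $3$ if $3\nmid p$, and it is congruent to $2q$ modulo $3$ if $3\mid p$ \cite{RG}. So we need only check that $q_1\equiv q_2\pmod3$ when $3\mid p$. If $3\mid d$, this follows from Step 1.

Suppose that $3\nmid d$, and let $3^k$ be the largest power of $3$ dividing $p$. The 3-primary torsion of $H$ is the direct sum of that of $H_1(M)$ and the 3-primary part of $\langle\mu\rangle$, which has order $3^k$. The sum is orthogonal for the linking forms of both $N_i$. The two forms agree on the first summand, and $\mu$ has self-linking $q_i/p$ in $N_i$, up to a common sign. Consider the Gauss sum
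\[
\textstyle\sum_x\exp\bigl(2\pi\sqrt{-1}\;3^{k-1}\operatorname{lk}(x,x)\bigr)
\]
over the 3-primary torsion. It is multiplicative under orthogonal sums, and it never vanishes on a group of odd order. So its value for $N_i$ is the Legendre symbol $(q_i|3)$ times a non-zero constant independent of $i$. As $N_1\cong^+N_2$, we get $q_1\equiv q_2\pmod3$.

\smallskip
\textbf{Step 3.} \emph{We have $d=1$.}

Put $c=m/d$. The plumbings for $A_0$ and $A$ are chains with $m-1$ and $c-1$ spheres of square $-2$. Consider a 4-manifold obtained by removing $r$ singular points of type $A_{n-1}$ from an orbifold. By the signature theorem \cite{APS}, the quantity $\sigma-r\,\eta(n)$, where $\eta(n)=(n-1)(n-2)/3n$, is multiplicative under covers, apart from the defects of the other boundary components. Here these defects again cancel. The cover $W_A\to W_{A_0}$ has degree $d\,r_A/r_{A_0}$, so
\[
\sigma(W_A)/r_A=\eta(c)-d\,(1+\eta(m))=-1-c\,(d^2-1)/3 .
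\]
Since the left side is at least $-1$, we conclude that $d=1$.
\end{proof}

We record one more outcome of this proof. \emph{The quotient $A=A_0$ is definite, and all its spheres have norm $2$.}

\subsection{The cores}

\begin{proof}[Proof of Theorem \ref{cores}]
We show by induction on $n$ that $K_1$ and $K_2$ die in all groups of $\mathcal P_n$. This is clear for $n=0$, so assume it for some $n\geq 0$.

Consider the finite quotients of $\pi_1N_1$ that factor through a group in $\mathcal P_n$. Let $G_k$ be the quotient of $\pi_1N_1$ by the intersection of the kernels of those of order at most $k$. By the inductive hypothesis, $\pi_1T$ dies in $G_k$, and the same construction for $N_2$ gives the same quotient of $\pi_1M$. So $G_k$ is admissible, and it is definite by Lemma \ref{mult}.

Put $\hL=\varprojlim G_k$ and $\Pi=\hL\rtimes\Z$, and let $\Lambda$ be the image of $\pi_1M$ in $\hL$. The group $\hL$ embeds in a product of profinite completions of groups in $\mathcal P_n$. Hence $\Pi$ is torsion-free, $\Q\Pi$ has no zero divisors, and $\Z\Lambda$ is an Ore domain.

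We label the boundary tori of $M_{G_k}$ by the elements of $G_k$, so that coordinates lie in $\Q[G_k]$. For $x,y\in E_{G_k}$, set
\[
\textstyle[x,y]=\sum_{\gamma\in G_k\rtimes\Z}\ip x{\gamma y}\,\gamma .
\]
This pairing is Hermitian for the involution $\gamma^*=\gamma^{-1}$, and it commutes with push-forward. For $x,x'\in U_{G_k,0}$, formula \eqref{form} reads $[x,x']=\Delta\, b\,a'^*$.

Let $\mathcal K$ be the skew field of fractions of $\Z\Lambda$. By duality, the kernel of $\mathcal K^2=H_1(T;\mathcal K)\to H_1(M;\mathcal K)$ has dimension one. Clearing denominators, we find a non-zero pair $(a_0,b_0)\in(\Z\Lambda)^2$ with $a_0s_1=b_0s_2$ in $H_1(M;\Z\Lambda)$. Its images are the coordinates of classes $h_k\in L_{G_k}\cap U_{G_k,0}$. These are compatible under push-forward, have bounded norm, and are non-zero for large $k$. Moreover, $[h_k,h_k]$ is the image of the fixed element
\[
w=\Delta\, b_0a_0^*\in\Z\Lambda\smallsetminus\{0\}.
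\]

\smallskip
\textbf{Claim 1.} \emph{There are an integer $\nu>0$, an element $u\in\Q\hL$ and, for all large $k$, compatible classes $v_k\in L_{G_k}$ orthogonal to the spheres, such that}
\[
[v_k,v_k]=\nu,\qquad h_k=u\,v_k,\qquad \nu\,uu^*=w .
\]

\emph{Proof of Claim 1.} We first pass to covers in which the spheres have norm $2$. Let $G_k'$ be the image of $\pi_1M$ in $G_k\times A$. It is admissible, and it is definite by Lemma \ref{mult} applied to $G_k'\to A$. Its spheres have norm $2$. Put $\hL'=\varprojlim G'_k$ and $F_k=\ker(\hL'\to G_k')$. The group $D=\ker(\hL'\to\hL)$ embeds in $A$, so it is finite, and $G_k=G_k'/D$ for large $k$.

By Lemma \ref{free}, the sets of unit vectors of the lattices $L_{G_k'}$ form an inverse system. Let $\widehat L$ be the lattice whose unit vectors are the points of the inverse limit. An element $x\in\widehat L$ is a finite combination of these, and it has images $x^{(k)}\in L_{G_k'}$. Conversely, a compatible sequence of bounded norm comes from an element of $\widehat L$, since the sizes of its supports are non-decreasing and bounded. The group $F_k$ acts freely on the unit vectors up to sign, and
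\begin{equation}\label{push}
\textstyle\ip{x^{(k)}}{y^{(k)}}=\sum_{g\in F_k}\ip x{gy}.
\end{equation}
As $F_k$ has finite index in $\hL'$, the stabilizer in $\hL'\rtimes\Z$ of $\pm x$ is finite for every non-zero $x\in\widehat L$. Since $\Pi$ is torsion-free, this stabilizer lies in $D$.

A compatible sequence of spheres defines a vector of the form $\pm e\pm e'$ in $\widehat L$. Let $\mathcal O\subset\widehat L\otimes\Q$ be the orthogonal complement of all these vectors. By \eqref{push}, $\mathcal O$ consists of the $x$ for which every $x^{(k)}$ is orthogonal to the spheres. Form a graph on the unit vectors up to sign, with an edge for each vector $\pm e\pm e'$ as above. Each component of the graph supports at most one line of $\mathcal O$, and such a line is spanned by a vector with coefficients $\pm1$. These vectors form an orthogonal basis of $\mathcal O$, permuted up to sign by $\hL'\rtimes\Z$. Summing them over $D$ and discarding zeros and repetitions gives an orthogonal basis of the invariant subspace $\mathcal O^D$. The group $\Pi$ permutes this basis freely up to sign.

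Let $v$ be a vector of this basis and let $k$ be large. The class $v^{(k)}$ is represented in $H_2(Z_{G_k'};\Z)$. Let $v_k$ be its push-forward along the $D$-cover $Z_{G_k'}\to Z_{G_k}$. By \eqref{push},
\[
[v_k,v_k]=|D|\,|v|^2=:\nu ,
\]
and basis vectors in different $\Pi$-orbits give classes with $[v_k,v'_k]=0$. Each orbit thus yields $|G_k|$ orthogonal vectors per unit of time in $\bigoplus_jU_{G_k,j}$. As $\dim U_{G_k}=|G_k|$, there is at most one orbit.

The transfers of the $h_k$ to $Z_{G_k'}$ form a compatible sequence of bounded norm, and so define a non-zero element of $\mathcal O^D$. Therefore $\mathcal O^D=\Q\Pi\cdot v$ for a basis vector $v$. Pushing back down, we find $u\in\Q\Pi$ with $h_k=uv_k$ for all large $k$. Computing $[h_k,h_k]$ gives $\nu\,uu^*=w$.

Write $u=\sum_{j=j_0}^{j_1}u_j$ with $u_j\in\Q\hL\,t^j$ and $u_{j_0},u_{j_1}\neq0$. The part of $uu^*$ of degree $j_1-j_0$ in $t$ is $u_{j_1}u_{j_0}^*$, which is non-zero because $\Q\Pi$ has no zero divisors. Since $w$ has degree zero, $j_0=j_1$. Replacing $v$ by $t^{j_0}v$, we get $u\in\Q\hL$. \hfill$\square$

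\smallskip
The class $h_k=uv_k$ lies at time $0$. However, $u$ may become a zero divisor in $\Q[G_k]$, so the same statement for $v_k$ needs an argument.

\smallskip
\textbf{Claim 2.} \emph{For all large $k$, we have $v_k\in U_{G_k,0}$.}

\emph{Proof of Claim 2.} Suppose that the latest time $j$ at which $v_k$ has a non-zero component is positive. The case in which the earliest such time is negative is symmetric.

For $k'\geq k$, Lemma \ref{integral}(ii) gives $x\in H_2(Z_{G_{k'}};\Z)$, supported at times $\geq j$, whose $a$-coordinate at time $j$ is a basis vector. We choose the corresponding torus over a fixed torus of $M_{G_k}$. Put
\[
\textstyle y_{k'}=\sum_{g\in G_{k'}}\ip{v_{k'}}{gx}\,g\in\Z[G_{k'}].
\]
Since $uv_{k'}=h_{k'}$ lies at time $0$, we have $uy_{k'}=0$. The image $y$ of $y_{k'}$ in $\Z[G_k]$ does not depend on $k'$: by \eqref{form}, its coefficients are $\Delta$ times the entries of the $b$-coordinate of $v_k$ at time $j$. In particular $y\neq0$. Fix a prime $\ell$ with $y\not\equiv0\pmod\ell$.

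Choose a quotient $B\in\mathcal P_n$ of $\Lambda$ through which $G_k$ factors, and such that $w$ is non-zero in $\Z B$. Embed $B$ in $GL_r(\Z)$, and let $Q_i$ be the image of $B$ in $G_k\times GL_r(\Z/\ell^i)$. The kernel $R_i$ of $Q_i\to Q_1$ is an $\ell$-group. Each $Q_i$ is a quotient of some $G_{k'}$. Let $z\in\Z[Q_i]$ be the image of $y_{k'}$, so that $uz=0$.

Write $z=\sum_c c\,z_c$, where $c$ runs over coset representatives of $R_i$ and $z_c\in\Z[R_i]$. Since $z$ maps to $y$, some $z_c$ has augmentation prime to $\ell$. This $z_c$ is a unit of the local ring $\mathbb F_\ell[R_i]$. Hence the elements $zg$ with $g\in R_i$ are linearly independent. They lie in the kernel of left multiplication by $u$ on $\Q[Q_i]$. That kernel has the same dimension as the kernel of $u^*$, which is also the kernel of $w=\nu\,uu^*$. So $\dim\ker w\geq|Q_i|/|Q_1|$ for all $i$, contradicting \eqref{luck}. \hfill$\square$

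\smallskip
We can now complete the induction. By Claim 2 and Lemma \ref{integral}(i), the class $v_k$ has coordinates $a,b\in\Z[G_k]$ with
\[
as_1=bs_2\ \text{ in }H_1(M_{G_k}),\qquad \Delta\, ba^*=\nu .
\]
The second equation shows that $a$ and $b$ are invertible in $\Q[G_k]$, and that $\Delta\,a^*b=\nu$. In $H_1(N_{1,G_k})$ the first equation becomes $bs_2=0$. Multiplying by $\Delta a^*$ gives $\nu s_2=0$. As $s_2$ is homotopic to $K_1^{\pm\Delta}$, the element $K_1^{\nu\Delta}$ is trivial in $H_1(N_{1,G_k})$. The exponent $\nu\Delta$ does not depend on $k$.

Let $\varphi\colon\pi_1N_1\to B$ be onto, with $B\in\mathcal P_{n+1}$, and let $B_0$ be an abelian normal subgroup with $B/B_0\in\mathcal P_n$. Suppose that $\varphi(K_1)\neq1$. Since $B$ is torsion-free and residually finite, $\varphi(K_1)^{\nu\Delta}$ survives in a finite quotient $\overline B$. Let $\overline B_0$ be the image of $B_0$. For large $k$, the group $\overline B/\overline B_0$ is a quotient of $G_k$, so $\pi_1N_{1,G_k}$ maps into the abelian group $\overline B_0$. This map does not kill $K_1^{\nu\Delta}$, a contradiction. The same argument, with $a$ and $b$ exchanged, applies to $K_2$.
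\end{proof}

\subsection{Null-homotopic cores}

We first remove the assumption on I-cobordisms from Gabai's theorem.

\begin{lemma}\label{null}
If $M$ is irreducible and $H_2(M)\neq0$, then at most one filling of $M$ has null-homotopic core.
\end{lemma}

\begin{proof}
Choose an incompressible norm-minimizing surface $S$ in a non-zero class. Let $V\subset M\smallsetminus S$ be an I-cobordism from $T$ to a torus $T'$, and let $M'$ be the rest of $M$. The torus $T'$ is incompressible in $V$, by definition. It is also incompressible in $M'$: otherwise irreducibility would make $M'$ a solid torus, although it contains $S$. A composition of I-cobordisms is an I-cobordism. By Haken finiteness, we can therefore choose $V$ maximal, and then Gabai's theorem applies to $M'$.

Suppose that the core $K$ of $M(s)$ is null-homotopic. It has infinite order in $H_1(V(s))$, so $\pi_1V(s)$ does not inject into $\pi_1M(s)$. Hence $T'$ compresses in $V(s)$. Thus $V(s)=(S^1\times D^2)\#Y$ and $M(s)=M'(s')\#Y$, where $Y$ is closed and $s'$ is the slope on $T'$ rationally proportional to $s$ in $H_1(V)$. The map that collapses $Y$ sends $K$ to a non-zero power of the core of $M'(s')$, so this core has finite order. By Gabai's theorem there is at most one such $s'$, and $s'$ determines $s$.
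\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $s_1\neq s_2$. Write $M=M'\#Y$ with $M'$ irreducible and $Y$ closed. By uniqueness of oriented prime decompositions, $M'(s_1)\cong^+M'(s_2)$. The group $\pi_1M'(s_1)$ is a subgroup of $\pi_1M(s_1)$, so it is residually poly-$\Z$.

If this group is trivial, then both $M'(s_i)$ are 3-spheres, by the Poincar\'e conjecture. By \cite{GL}, both cores are then unknots. Otherwise $b_1(M'(s_1))>0$. Since $s_1\neq\lambda$, this gives $b_1(M')\geq2$, and hence $H_2(M')\neq0$. By Theorem \ref{cores}, the cores of both $M'(s_1)$ and $M'(s_2)$ are null-homotopic. This contradicts Lemma \ref{null}.
\end{proof}

\section{Application to surface bundles and finite covers}\label{apps}

We use the classical fact that free groups and orientable surface groups are residually torsion-free nilpotent. Finitely generated torsion-free nilpotent groups are poly-$\Z$.

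\begin{lemma}\label{lift}
Let $\varphi\colon\Gamma\to B$ be onto a poly-$\Z$ group, and let $\Gamma'$ be the preimage of a finite-index normal subgroup of $B$. An element that survives in a poly-$\Z$ quotient of $\Gamma'$ also survives in a poly-$\Z$ quotient of $\Gamma$. In particular, if $\Gamma'$ is residually poly-$\Z$, then so is $\Gamma$.
\end{lemma}

\begin{proof}
Let $\psi\colon\Gamma'\to B'$ be a poly-$\Z$ quotient. Let $J$ be the intersection of $\ker\varphi$ with the finitely many conjugates of $\ker\psi$ in $\Gamma$. Then $\ker\varphi/J$ embeds in a finite power of $B'$, so $\Gamma/J$ is poly-$\Z$. Elements outside $\Gamma'$ already survive in $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}]
We treat the cases in the order in which they are needed.

\smallskip
\textbf{Case (a).} Here $\pi_1N=\pi_1F\rtimes\Z$ for a closed orientable surface $F$. The maximal torsion-free nilpotent quotients of $\pi_1F$ of each class are characteristic. So they extend to poly-$\Z$ quotients of $\pi_1N$, and these separate its elements.

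\smallskip
\textbf{Case (d).} A reduced word in a free product of two residually poly-$\Z$ groups stays reduced in some quotient $B_1*B_2$ with both $B_i$ poly-$\Z$. So consider a non-trivial $\gamma$ in the kernel of $B_1*B_2\to B_1\times B_2$. Choose finite quotients $\overline B_i$ in which the letters of $\gamma$ survive. The kernel $\Gamma'$ of $B_1*B_2\to\overline B_1\times\overline B_2$ maps onto the kernel of $\overline B_1*\overline B_2\to\overline B_1\times\overline B_2$. The latter is a finitely generated free group in which $\gamma$ survives. Now apply Lemma \ref{lift}.

\smallskip
\textbf{Case (c).} We allow a single closed piece. Index the pieces by a set $I$, and send the regular fiber of the $i$-th piece to the $i$-th basis vector of $\Q^I$. This extends uniquely to injective homomorphisms on the groups of the singular fibers and of the gluing tori. One relation remains in the standard presentation of each piece. It requires a product of commutators to equal a given $z_i\in\Q^I$. As the genus is positive, we can satisfy these relations in a central extension of $\Z^{2|I|}$ by $\Q^I$. Sending stable letters to $1$, we obtain a map $\varphi$ from $\pi_1N$ onto a finitely generated torsion-free nilpotent group $B$.

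For a cover $N'$ of $N$, let $Q(N')$ be obtained by collapsing each fiber, and each component of the preimage of a gluing torus, to a point. Let $N_B$ be the cover given by $\varphi$. In it the fibers are lines and the gluing surfaces are planes, so $\pi_1Q(N_B)=\ker\varphi$. For a finite cover, $Q(N')$ is a union of closed orientable surfaces glued at finitely many points. Its fundamental group is then residually poly-$\Z$, by the argument of case (d).

Give each surface of $Q(N)$ a flat or hyperbolic metric. The induced metrics on all $Q(N')$ are locally CAT(0), since the cone angles are multiples of $2\pi$ or infinite. Represent a non-trivial $\gamma\in\ker\varphi$ by a geodesic loop in $Q(N_B)$. This loop passes through finitely many cone points. At each one, it either turns through a finite angle or changes surface.

The cyclic subgroups of $B$ generated by the fibers are separable. We can therefore choose a finite quotient of $B$ whose cover $N'$ has no singular fibers, and has cone angles as large as we like at the collapsed tori. Our loop then projects to a geodesic loop in $Q(N')$, which is essential. Lemma \ref{lift} finishes this case.

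\smallskip
\textbf{Case (b).} If the base is a sphere, then $b_1>0$ forces the Euler number to vanish, and $N$ fibers over the circle. If the base is orientable of positive genus, case (c) applies. Otherwise the base is non-orientable with at least two cross-caps. A double cover defined by a primitive integral class of the base makes the number of cross-caps even, or makes the base orientable. When the number is even, the orientation character lifts to an integral class. So at most two applications of Lemma \ref{lift}, with $B=\Z$, reduce us to an orientable base of positive genus.
\end{proof}

\begin{proof}[Proof of Corollary \ref{virtual}]
Being residually poly-$\Z$ passes to subgroups, so it suffices to find one finite cover with this property.

By geometrization, a prime manifold is spherical, is $S^2\times S^1$, or is aspherical. In the first two cases there is nothing to prove. An aspherical manifold with a hyperbolic piece is virtually fibered \cite{Agol,PW}, and a Sol manifold is virtually a torus bundle. Any other aspherical manifold has a finite cover whose pieces are circle bundles over orientable surfaces of positive genus \cite{AFW}. After a further cover with bipartite dual graph, case (c) applies.

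In general, write the fundamental group as the free product of the groups $\Gamma_i$ of the prime summands. Choose residually poly-$\Z$ normal subgroups $\Gamma_i'\subset\Gamma_i$ of finite index. The kernel of the map to $\prod_i\Gamma_i/\Gamma_i'$ is a free product of a free group and of copies of the $\Gamma_i'$. It is residually poly-$\Z$ by case (d).
\end{proof}

\end{document}
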